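\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\td}{\mathtt{d}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
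\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Boundary shocks for the gSQG equation in bounded domains]{Stable and generic formation of boundary shocks for the generalized surface quasi-geostrophic equation in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove finite-time singularity formation for the inviscid generalized SQG equation in every smooth bounded planar domain and for every $\alpha\in(0,1)$. No symmetry is required of the domain or of the solution. A steep change of sign along the boundary turns into a jump that meets the boundary at nearly a right angle. The criterion is local and stable under uniform perturbations, and it implies that loss of continuity is generic among the continuous data that change sign along the boundary. In simply connected analytic domains we also construct local regular solutions from analytic data, so that polynomial data with a finite lifespan exist in the whole range of $\alpha$. The Green function is not explicit, and we split it, up to the boundary, into the half-plane kernel and a remainder that disappears at small scales. The asymmetric perturbations of the front are governed by a nonlocal operator, which we conjugate to a pure transport by solving a difference equation for its Mellin symbol.
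\end{abstract}

\tableofcontents

\section{Introduction}

Let $\bD\subset\RR^2$ be a bounded domain with smooth boundary. This paper is about the loss of regularity for the inviscid generalized surface quasi-geostrophic (gSQG) equation
\begin{equation}\label{gSQG}
\left\{\begin{array}{ll}
\partial_t\theta+u\cdot\nabla\theta=0, & (t,x)\in[0,\infty)\times\bD,\\
u=\nabla^\perp(-\Delta)^{-1+\frac\alpha2}\theta,\\
\theta_{|t=0}=\theta_0,
\end{array}\right.
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$, $\Delta$ is the Dirichlet Laplacian of $\bD$, and $\alpha\in(0,1)$. The opposite sign convention for $u$ amounts to replacing $\theta$ by $-\theta$. The family \eqref{gSQG}, considered in \cite{CFMR}, joins the 2D Euler equation ($\alpha=0$) to the SQG equation ($\alpha=1$) of \cite{CMT}.

Euler flows stay smooth, but Kiselev and \v{S}ver\'ak \cite{KS} showed that in a disc the vorticity gradient can grow double exponentially at the boundary. Their solutions are odd and are modelled on the cross of Bahouri and Chemin \cite{BC}. Xu \cite{Xu} extended the construction to domains with a symmetry axis. For $\alpha>0$ the same scenario leads to singularities. Kiselev, Ryzhik, Yao and Zlato\v{s} \cite{KRYZ} proved this for patches in the half-plane when $\alpha<\frac1{12}$, and Gancedo and Patel \cite{GP} reached $\alpha<\frac13$. Zlato\v{s} \cite{Z} obtained local well-posedness in anisotropic Lipschitz spaces, together with blow-up from smooth data in the half-plane, for $\alpha\leqslant\frac12$. He also proved ill-posedness in these spaces for $\alpha>\frac12$. Related results are in \cite{JKY,JKM}, more general multipliers are treated in \cite{MTXX}, and touching patches in the plane are treated in \cite{JZ}. The half-plane blow-up proofs use the explicit kernel and odd symmetry to keep a trapezoid inside the solution. As explained in \cite{Z}, the sharpest known form of this argument breaks down just above $\alpha=\frac12$.

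In bounded domains, the known results on the inviscid equations concern global weak solutions \cite{CN1,N}, local strong solutions vanishing on the boundary \cite{CN2}, and special global solutions. In particular, Hmidi, Xue and Xue \cite{HXX} constructed rotating patches in the disc. They dealt with the implicit Green function by splitting it, through the heat kernel, into the planar kernel and a remainder that is smooth inside the domain. They also point out that the question of global regularity versus blow-up is open in this setting. To our knowledge, no singularity has been established for \eqref{gSQG} in a smooth bounded domain, for any $\alpha\in(0,1)$.

Our aim is to show that singularities occur in every such domain and for every such $\alpha$. We first specify the solutions. For bounded $\theta$ the velocity is continuous on $\overline\bD$ and tangent to $\partial\bD$. A bounded function $\vartheta$ is \emph{transported by $u$} if
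\[
\int_\bD\vartheta(t)\varphi(t)\,\dd x-\int_\bD\vartheta(0)\varphi(0)\,\dd x=\int_0^t\!\!\int_\bD\vartheta\,(\partial_t\varphi+u\cdot\nabla\varphi)\,\dd x\,\dd s
\]
for every $t$ and every Lipschitz function $\varphi$. We call a solution $\theta$ of \eqref{gSQG} \emph{admissible} if to each Lipschitz function $\beta:\RR\to\RR$ one can assign, linearly in $\beta$, a function $\theta_\beta$ transported by $u$ such that
\[
\theta_\beta(0)=\beta(\theta_0),\qquad\theta_{\mathrm{id}}=\theta,\qquad\theta_1=1,\qquad
\theta_\beta\geqslant0\ \text{ whenever }\beta\geqslant0\text{ on }[-\|\theta_0\|_{L^\infty},\|\theta_0\|_{L^\infty}].
\]
Every renormalized solution is admissible, with $\theta_\beta=\beta(\theta)$. This includes the solutions that are continuous on $\overline\bD$ and locally Lipschitz inside. Moreover, every bounded datum has a global admissible solution, see Lemma \ref{lem:exist}.

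We shall use area-preserving coordinates near a boundary point. Let $\mathbf c$ be an arc-length parametrization of $\partial\bD$ with $\bD$ on its left, let $\mathbf n$ be the inner normal, and let $\varkappa$ be the curvature. Set
\[
\Phi(x)\triangleq\mathbf c(x_1)+h(x)\mathbf n(x_1),\quad\text{where }\ h-\tfrac12\varkappa(x_1)h^2=x_2,\qquad Q_L\triangleq(-L,L)\times(0,L).
\]
There is $d_0=d_0(\bD)\in(0,1)$ such that $\Phi$ is a smooth chart on $\overline{Q_{2d_0}}$, whatever the base point $\mathbf c(0)$. Its Jacobian equals $1$, and $D\Phi$ is a rotation on $\{x_2=0\}$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\alpha,\sigma\in(0,1)$. There exists $\eps=\eps(\alpha,\sigma)\in(0,\frac12)$, and for every smooth bounded domain $\bD$ there exists $c_0=c_0(\bD,\alpha,\sigma)>0$, with the following property. Let $\theta_0\in L^\infty(\bD)$. Assume that for some base point, some $A>0$ and some $0<\ell\leqslant d\leqslant d_0$,
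\begin{align}
&|\theta_0\circ\Phi|\leqslant(1+\eps)A\quad\text{in }Q_d,\label{H1}\\
&\pm\theta_0\circ\Phi\geqslant(1-\eps)A\quad\text{in }\{\eps\ell\leqslant\pm x_1\leqslant\ell,\ 0<x_2\leqslant\ell\},\label{H2}\\
&\ell^\alpha\|\theta_0\|_{L^\infty}\leqslant c_0Ad.\label{H3}
\end{align}
Then there is a time $0<t_*\leqslant\ell^\alpha/(2A)$ such that, for every $t\in[t_*,2t_*]$ and every admissible solution defined on $[0,t]$, there is $p\in(-d,d)$ with
\begin{equation}\label{jump}
\limsup_{r\to0}\frac1{|Q_r|}\int_{Q_r}\big|\theta\big(t,\Phi(pe_1+x)\big)-A\sgn x_1\big|\,\dd x\leqslant\sigma A.
\end{equation}
In particular $\theta(t)$ is discontinuous at the boundary point $\mathbf c(p)$.
\end{theorem}

Our second result provides regular solutions to which Theorem \ref{thm:main} applies. This includes the range $\alpha>\frac12$, where the Lipschitz theory of \cite{Z} is ill-posed. We call a solution \emph{regular} if it is continuous in time with values in one of the spaces $X_\tau$ of Section \ref{sec:LWP}. Such a solution is smooth in $\bD$, and all its derivatives along vector fields tangent to $\partial\bD$ are continuous on $\overline\bD$.

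\begin{theorem}\label{thm:LWP}
Let $\alpha\in(0,1)$ and let $\bD$ be bounded and simply connected with real analytic boundary, for instance the unit disc. Every datum that is real analytic near $\overline\bD$ generates a unique local regular solution of \eqref{gSQG}. If the datum satisfies \eqref{H1}--\eqref{H3}, the lifespan of this solution is at most $\ell^\alpha/(2A)$.
\end{theorem}

Since the criterion is local, it can be met by a small perturbation of any datum that vanishes at one boundary point.

\begin{corollary}\label{cor:gen}
Let $\alpha\in(0,1)$ and let $\bD$ be smooth and bounded. For $\tau>0$, let $\mathcal B_\tau$ be the interior in $C(\overline\bD)$ of the set of data for which no admissible solution is continuous on $[0,\tau]\times\overline\bD$.
\begin{enumerate}[\rm(i)]
\item Every Lipschitz function with a zero on $\partial\bD$ is a limit in $C^\beta(\overline\bD)$, for any given $\beta<\alpha$, of polynomials belonging to $\mathcal B_\tau$.
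\item Let $\mathcal U\subset C(\overline\bD)$ be the open set of data that take both signs on some component of $\partial\bD$. Then $\mathcal B_\tau\cap\mathcal U$ is open and dense in $\mathcal U$. Hence a Baire generic datum in $\mathcal U$ has no continuous admissible solution on any time interval.
\end{enumerate}
\end{corollary}

Some comments on these statements are in order.

\begin{remark}
The perturbations allowed by \eqref{H1}--\eqref{H3} have no symmetry, and the singular point is not known in advance. It drifts with the flow, in general over a distance much larger than $\ell$.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} holds in all smooth domains, whereas we construct regular solutions only in simply connected analytic ones. We prove no continuation criterion. A regular solution might therefore leave the spaces $X_\tau$ before it becomes discontinuous, but every admissible continuation has a jump at time $t_*$. Our argument does not apply to $\alpha\geqslant1$ or to data that vanish on all of $\partial\bD$.
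\end{remark}

Let us describe the proof. The starting point is the heat kernel splitting of \cite[Lemma 2.3]{HXX}. Its remainder is smooth only in the interior, while our singularity sits on the boundary. In Lemma \ref{lem:split} we carry the splitting up to the boundary, with the half-plane kernel as the explicit part. The remainder is then negligible under the scaling of the equation. The problem reduces to the stability of the steady front $S(x)=\sgn x_1$ in the half-plane under a small arbitrary forcing of the velocity.

We show that a solution close to $S$ at one scale is, a little later, equally close to a translate of $S$ at a smaller scale. Iteration produces the jump in finite time. The scheme is modelled on De Giorgi's improvement of flatness, see \cite{CRS} for a nonlocal version. Closeness is measured by the moment $\int x_1(S-\theta)\,\dd x$. Moments of this type have long been used for Euler flows \cite{ISG}, and here they are controlled by the elementary inequality \eqref{key}, which holds for every $\alpha$.

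The main difficulty is the bending of the front, which odd symmetry would exclude. It obeys a nonlocal dispersive equation on the half-line whose Mellin symbol is a sum of simple fractions with positive weights. This locates the zeros of the symbol and lets us conjugate the equation to a transport that empties a neighbourhood of the corner. The use of difference equations for Mellin symbols is familiar in kinetic theory \cite{EMV}. Finally, Theorem \ref{thm:LWP} rests on the resolvent representation of the fractional Laplacian, which is the operator form of the formula of Sneddon used in \cite{HXX}.

Section \ref{sec:tools} contains the splitting and some elementary estimates. In Section \ref{sec:front} we set up the model problem and state the improvement result. Section \ref{sec:spec} is devoted to the linearization and its spectral study. Theorem \ref{thm:main} and Corollary \ref{cor:gen} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:LWP} in Section \ref{sec:LWP}. Two auxiliary results are collected in the Appendix.

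\medskip
\noindent\textbf{Notation.}
\begin{enumerate}[$\bullet$]
\item $\HH\triangleq\RR\times(0,\infty)$, $\bar y\triangleq(y_1,-y_2)$, $S(x)\triangleq\sgn x_1$ and $\gamma\triangleq\alpha/4$.
\item In Sections \ref{sec:tools}--\ref{sec:proof} the constants $c,C>0$ depend only on $\alpha$. Further dependence is shown by a subscript.
\item $\chi$ is a fixed smooth nonincreasing function on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\end{enumerate}

\section{Tools}\label{sec:tools}

\subsection{The half-plane kernel}
The Green function of $(-\Delta)^{1-\frac\alpha2}$ in $\HH$ is
\[
G(x,y)=g(x-y)-g(x-\bar y),\qquad g(z)\triangleq c_\alpha|z|^{-\alpha},\qquad c_\alpha\triangleq\frac{4^{\alpha/2-1}\Gamma(\frac\alpha2)}{\pi\Gamma(1-\frac\alpha2)}.
\]
Set $J\triangleq\nabla_x^\perp G$. Its first component is $J_1=a-k$, where
\[
a(x,y)\triangleq\alpha c_\alpha\frac{x_2-y_2}{|x-y|^{2+\alpha}},\qquad k(x,y)\triangleq\alpha c_\alpha\frac{x_2+y_2}{|x-\bar y|^{2+\alpha}}.
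\]
Here $a$ is antisymmetric, while $k$ is symmetric and positive. We have
\begin{equation}\label{Jest}
|J(x,y)|\leqslant C|x-y|^{-1-\alpha},\qquad|J(x,y)-J(0,y)|\leqslant C|x||y|^{-2-\alpha}\quad\text{if }|y|\geqslant2|x|.
\end{equation}
The half-plane velocity $U[f]$ is defined for $f\in L^1\cap L^\infty$. Its renormalization $V[f]$ is defined for all $f\in L^\infty$:
\[
U[f](x)\triangleq\int_\HH J(x,y)f(y)\,\dd y,\qquad V[f](x)\triangleq\int_\HH\big(J(x,y)-J(0,y)\mathbf 1_{|y|>1}\big)f(y)\,\dd y.
\]
The two differ by a constant horizontal vector, and their second components vanish on $\partial\HH$. The increments of $V[f]$ commute with horizontal translations, and
\begin{equation}\label{Vest}
|V[f](0)|\leqslant C\|f\|_{L^\infty},\qquad|V[f](x)-V[f](x')|\leqslant C\|f\|_{L^\infty}|x-x'|^{1-\alpha}.
\end{equation}
Since $J(0,y)$ is even in $y_1$, we have $V[S]=\lim_{L\to\infty}U[S\mathbf 1_{Q_L}]$. Integrating in $y_2$ for the first component and in $y_1$ for the second gives
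\begin{equation}\label{B}
B(x)\triangleq V[S](x)=\Big(-4\int_0^{x_1}g(s,x_2)\,\dd s,\ 4\int_0^{x_2}g(x_1,s)\,\dd s\Big).
\end{equation}
This field compresses along the wall and ejects along the vertical axis. We put $c_*\triangleq4c_\alpha/(1-\alpha)$, so that $B_2(0,x_2)=c_*x_2^{1-\alpha}$ and $|B_1(x)|\leqslant c_*|x_1|^{1-\alpha}$.

\subsection{Splitting up to the boundary}
We use the classical bounds on the Dirichlet heat kernel of a smooth bounded domain \cite[Ch.~IV, Thm.~16.3]{LSU}:
\begin{equation}\label{heat0}
|\nabla_x^jH_\bD(t,x,y)|\leqslant C_\bD\,t^{-1-\frac j2}e^{-\frac{|x-y|^2}{C_\bD t}},\qquad j=0,1,2,\quad0<t\leqslant1.
\end{equation}
Together with the positivity of the first eigenvalue, they give
\begin{equation}\label{heat}
\|\nabla^je^{t\Delta}f\|_{L^\infty}\leqslant C_\bD\,t^{-\frac j2}e^{-c_\bD t}\|f\|_{L^\infty},\qquad j=0,1,2,\quad t>0.
\end{equation}
For $f\in L^\infty(\bD)$, the velocity in the chart is
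\[
u[f]\triangleq\frac1{\Gamma(1-\frac\alpha2)}\int_0^\infty t^{-\frac\alpha2}\nabla^\perp\big((e^{t\Delta}f)\circ\Phi\big)\,\dd t.
\]
Because $\Phi$ preserves area and orientation, a function transported by the velocity of $f$ is transported by $u[f]$ in the chart. We write $f^\sharp$ for $f\circ\Phi$ on $Q_{2d_0}$, extended by zero to $\HH$.

\begin{lemma}\label{lem:split}
There is a nondecreasing function $\omega$ with $\omega(0^+)=0$, depending only on $\bD$ and $\alpha$, such that the following holds whenever $\|f\|_{L^\infty}\leqslant1$.
\begin{enumerate}[\rm(i)]
\item $\|u[f]\|_{C^{1-\alpha}(Q_{d_0})}\leqslant C_\bD$.
\item The remainder $v\triangleq u[f]-U[f^\sharp]$ satisfies
\[
|v(pe_1+x)-v(pe_1)|\leqslant\omega(r)\,r^{1-\alpha}\qquad\text{for }|p|,r\leqslant\tfrac{d_0}2,\ x\in\overline{Q_r}.
\]
\item If $d\leqslant d_0$ and $f=0$ in $\Phi(Q_{d/2})$, then $|\nabla u[f]|\leqslant C_\bD d^{-\alpha}$ in $Q_{d/4}$.
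\end{enumerate}
\end{lemma}

\begin{proof}
Point (i) follows from \eqref{heat}, by cutting the time integral at $|x-x'|^2$. Point (iii) follows from \eqref{heat0} and \eqref{heat}, since $\int_0^\infty t^{-1-\alpha/2}e^{-d^2/t}\dd t=Cd^{-\alpha}$.

For (ii), let $w(t)\triangleq(e^{t\Delta}f)\circ\Phi-e^{t\Delta_\HH}f^\sharp$. Then $\Gamma(1-\frac\alpha2)\,v=\int_0^\infty t^{-\alpha/2}\nabla^\perp w\,\dd t$, and $|\nabla^jw|\leqslant C_\bD t^{-j/2}$ for $j\leqslant2$. We claim that for each fixed $N\geqslant1$,
\begin{equation}\label{claim}
\sup\big\{\sqrt t\,|\nabla w(t,x)|:\ \|f\|_{L^\infty}\leqslant1,\ |x_1|\leqslant d_0,\ x_2\leqslant N\sqrt t\big\}\longrightarrow0\quad\text{as }t\to0.
\end{equation}
Take any sequences $t_n\to0$, $f_n$, $x^n$ as in \eqref{claim}, and set $w_n(s,y)\triangleq w(t_ns,x^n_1e_1+\sqrt{t_n}\,y)$. Then $w_n=h_n-\tilde h_n$, where $h_n$ and $\tilde h_n$ are bounded by $1$, vanish on the wall, and have the same initial value on boxes exhausting $\HH$. They solve
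\[
\partial_sh_n=\dv(\mathcal M_n\nabla h_n),\qquad\partial_s\tilde h_n=\Delta\tilde h_n.
\]
Here $\mathcal M_n\to\mathrm{Id}$ in $C^1_{\rm loc}(\overline\HH)$, because $D\Phi$ is a rotation on the wall. By the derivative bounds and the equations, a subsequence of $(w_n,\nabla w_n)$ converges locally uniformly in $(0,\infty)\times\overline\HH$. The limit $w_\infty$ is bounded and satisfies $\iint w_\infty(\partial_s+\Delta)\varphi=0$ for all $\varphi\in C_c^\infty([0,\infty)\times\overline\HH)$ vanishing on the wall. Its odd extension is thus a bounded solution of the heat equation with zero datum. Hence $w_\infty=0$, which proves \eqref{claim}.

Now cut the integral defining $v(pe_1+x)-v(pe_1)$ at $r^2/N^2$ and $N^2r^2$. The bound on $\nabla w$ shows that the first piece is at most $C_\bD(r/N)^{1-\alpha}$. The bound on $\nabla^2w$ shows that the last piece is at most $C_\bD r(Nr)^{-\alpha}$. By \eqref{claim}, the middle piece is $o(r^{1-\alpha})$ as $r\to0$ for fixed $N$. It remains to let $N\to\infty$.
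\end{proof}

\subsection{Two inequalities}
If $|\theta|\leqslant1$, the function $\eta=S-\theta$ satisfies
\begin{equation}\label{sign}
|\eta|\leqslant2,\qquad x_1\eta\geqslant0.
\end{equation}

\begin{lemma}\label{lem:ineq}
Let $\eta$ satisfy \eqref{sign} and have bounded support. Then on each horizontal line,
\begin{equation}\label{row}
\Big(\int|\eta|\,\dd x_1\Big)^2\leqslant8\int x_1\eta\,\dd x_1.
\end{equation}
Moreover, let $n(x,y)=\mathsf n(x_1-y_1,x_2+y_2)$ with $\mathsf n$ even in its first variable and $0\leqslant n\leqslant k$. Then
\begin{equation}\label{key}
\iint n(x,y)\eta(x)\eta(y)\,\dd x\,\dd y\leqslant4\int|\eta(x)|\int_0^{|x_1|}\!\!\int_0^\infty\mathsf n(s,x_2+y_2)\,\dd y_2\,\dd s\,\dd x.
\end{equation}
For $n=k$ the right-hand side equals $-\int\eta B_1\,\dd x$.
\end{lemma}

\begin{proof}
For a given mass, $\int|x_1||\eta|\,\dd x_1$ is smallest when $|\eta|=2$ on a centred interval. This gives \eqref{row}.

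In \eqref{key}, the pairs with $x_1y_1<0$ contribute a nonpositive amount. By symmetry, the other pairs contribute twice the integral over $\{0<y_1/x_1<1\}$. On that set we use $|\eta(y)|\leqslant2$. The last assertion follows from \eqref{B}, since for $n=k$ the integral in $y_2$ equals $g(s,x_2)$.
\end{proof}

\section{Dynamics near a right-angle front}\label{sec:front}

Let $\kappa\in(0,1)$. A \emph{$\kappa$-solution} on a time interval is a pair $(\theta,u)$ with the following properties.
\begin{enumerate}[$\bullet$]
\item $\theta$ is weak-$*$ continuous in time with values in $L^\infty(\HH)$, and $|\theta|\leqslant1$.
\item $u$ is continuous and divergence-free in $\overline{Q_{1/\kappa}}$, with $u_2=0$ on the wall.
\item $\theta$ is transported by $u$ in $Q_{1/\kappa}$, where test functions need not vanish on the wall.
\item $|u-V[\theta]|\leqslant\kappa$ in $Q_{1/\kappa}$.
\end{enumerate}
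With $\eta\triangleq S-\theta$, we define the \emph{excess}
\[
\cE(\theta)\triangleq\sup_{L\geqslant1}L^{-3-2\gamma}\int_{Q_L}x_1\eta\,\dd x.
\]
By \eqref{row}, for $L\geqslant1$,
\begin{equation}\label{mass}
\int_0^L\Big(\int_{-L}^L|\eta|\,\dd x_1\Big)^2\dd x_2\leqslant8\,\cE L^{3+2\gamma},\qquad\int_{Q_L}|\eta|\,\dd x\leqslant C\sqrt\cE\,L^{2+\gamma}.
\end{equation}
We fix once and for all
\[
T\triangleq2+\frac1{\alpha c_\alpha},\qquad K\triangleq(1+2\alpha c_*T)^{1/\alpha}.
\]
We say that $\theta$ is \emph{$\delta$-flat} if $\cE(\theta)\leqslant\delta$ and $\theta=S$ on $\{1\leqslant|x_1|\leqslant K,\ x_2\leqslant1\}$. The core of the paper is the next statement, which is proved in Section \ref{sec:proof}.

\begin{proposition}\label{prop:step}
There exist $\rho,\delta_0\in(0,1)$, depending only on $\alpha$ and with $\rho^\alpha\leqslant\frac12$, such that the following holds for $\delta\leqslant\delta_0$ and $\kappa=\delta^{1/\gamma}$. If $(\theta,u)$ is a $\kappa$-solution on $[0,T]$ and $\theta(0)$ is $\delta$-flat, then $x\mapsto\theta(T,Pe_1+\rho x)$ is $\delta$-flat for some $|P|\leqslant1$.
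\end{proposition}

We shall often use the following identity. Let $\varphi$ be a time-independent test function. Since $\int Su\cdot\nabla\varphi\,\dd x=-2\int_0^\infty(u_1\varphi)(0,x_2)\,\dd x_2$, we have
\begin{equation}\label{ident}
\frac{\dd}{\dd t}\int\eta\varphi\,\dd x=\int\eta\,u\cdot\nabla\varphi\,\dd x+2\int_0^\infty(u_1\varphi)(0,x_2)\,\dd x_2.
\end{equation}

\subsection{Propagation of the excess}

\begin{lemma}\label{lem:apriori}
Let $\delta\in(0,1)$ and $\kappa=\delta^{1/\gamma}$. Let $(\theta,u)$ be a $\kappa$-solution on $[0,T']$, with $T'\leqslant2T$ and $\cE(\theta(0))\leqslant\delta$. Then $\cE(\theta(t))\leqslant C\delta$ on $[0,T']$.
\end{lemma}

\begin{proof}
The scales $L\geqslant1/(2\kappa)$ contribute at most $2L^{-2\gamma}\leqslant C\delta^2$ to $\cE$. For $1\leqslant L<1/(2\kappa)$, set $\varphi\triangleq\chi(|x_1|/L)\chi(x_2/L)$ and $N_L\triangleq\int x_1\eta\varphi\,\dd x$. By \eqref{ident},
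\[
N_L'=\int\eta\varphi u_1\,\dd x+\int x_1\eta\,u\cdot\nabla\varphi\,\dd x.
\]
We call a term \emph{acceptable} if it is at most $C\cE L^{3+2\gamma-\alpha}+C\kappa L^2$. The second integral is acceptable, because $|u|\leqslant CL^{1-\alpha}$ in $Q_{2L}$.

In the first integral we write $u=B-V[\eta]+O(\kappa)$. By \eqref{Jest}, \eqref{mass} and a dyadic summation, which converges because $\gamma<\alpha$,
\[
\big|V[\eta]-U[\eta\mathbf 1_{Q_{6L}}]\big|\leqslant C\sqrt\cE\,L^{1-\alpha+\gamma}\quad\text{in }Q_{2L}.
\]
Up to acceptable terms, we are thus left with
\begin{equation}\label{left}
\int\varphi\eta B_1\,\dd x+\iint_{Q_{6L}^2}\varphi(x)\,(k-a)(x,y)\,\eta(x)\eta(y)\,\dd x\,\dd y.
\end{equation}
By antisymmetry we may replace $\varphi(x)a$ by $\frac12(\varphi(x)-\varphi(y))a$, which is bounded by $CL^{-1}|x_2-y_2|^{-\alpha}$. Schur's test and the first bound in \eqref{mass} show that this term is acceptable.

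By \eqref{key} applied to $\eta\mathbf 1_{Q_L}$, and since $\eta B_1\leqslant0$, the first integral in \eqref{left} plus the contribution of $k$ over $Q_L^2$ is nonpositive. In the remaining contribution of $k$, one of the two points, say $x$, lies outside $Q_L$. If $x_2\geqslant L$, we use $k\leqslant CL^{-1-\alpha}$ and \eqref{mass}. If $|x_1|\geqslant L$, we use $|\eta(x)|\leqslant x_1\eta(x)/L$ and $\int_{Q_{6L}}k\,\dd y\leqslant CL^{1-\alpha}$. Both parts are acceptable.

Integrating in time and taking the supremum over $L$ gives $\cE(\theta(t))\leqslant C\delta+C\int_0^t\cE(\theta(s))\,\dd s$. Gronwall's lemma ends the proof.
\end{proof}

\subsection{Propagation of the plateaus}

\begin{lemma}\label{lem:barrier}
For every $e\in(0,1)$ there is $\iota>0$ with the following property. Let $(\theta,u)$ be a $\kappa$-solution on $[0,T]$ with $1/\kappa>K+1$. Assume that $|u-B|\leqslant\iota$ in $Q_{K+1}$, and that $\theta(0)=S$ on $\{1\leqslant|x_1|\leqslant K,\ x_2\leqslant1\}$. Then
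\[
\theta(t)=S\quad\text{on }\{e\leqslant|x_1|\leqslant1,\ x_2\leqslant1\}\quad\text{for all }t\in[T-1,T].
\]
\end{lemma}

\begin{proof}
By symmetry we only treat $x_1>0$. Set
\[
Z(t)\triangleq\big(1+2\alpha c_*(T-t)\big)^{1/\alpha},\qquad z(t)\triangleq\sgn(1-2\alpha c_\alpha t)\,|1-2\alpha c_\alpha t|^{1/\alpha}.
\]
Then $Z'=-2c_*Z^{1-\alpha}$ and $z'=-2c_\alpha|z|^{1-\alpha}$. Also $Z(0)=K$, $Z\geqslant1$, $z(0)=1$, and $z\leqslant-1$ on $[T-1,T]$. Consider
\[
b_1\triangleq x_1-e,\qquad b_2\triangleq1-x_2,\qquad b_3\triangleq Z(t)-x_1,\qquad b_4\triangleq x_1-x_2-z(t),
\]
and the compact set $\mathcal K\subset[0,T]\times\overline\HH$ where all $b_j\geqslant0$. We claim that
\[
(\partial_t+B\cdot\nabla)b_j<0\quad\text{on }\mathcal K\cap\{b_j=0\}.
\]
For $j=1,2,3$ this follows from $B_1<0$, from $B_2>0$, and from $|B_1|\leqslant c_*x_1^{1-\alpha}$ respectively. For $j=4$ we use $|z|\leqslant x_1+x_2$ and, by \eqref{B}, $B_2-B_1\geqslant4c_\alpha(x_1+x_2)^{1-\alpha}$.

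By compactness, if $\iota$ is small then $(\partial_t+u\cdot\nabla)b_j\leqslant0$ on $\mathcal K\cap\{b_j\leqslant\iota\}$. Thus $\varphi\triangleq\min(\iota,b_1,\dots,b_4)_+$ satisfies $(\partial_t+u\cdot\nabla)\varphi\leqslant0$. The function $1-\theta\geqslant0$ is transported by $u$, so $\int(1-\theta)\varphi\,\dd x$ is nonincreasing. It vanishes at $t=0$, hence at all times. For $t\geqslant T-1$ we have $\varphi>0$ on $(e,1)\times(0,1)$, and the lemma follows.
\end{proof}

\section{Linearization and spectral study}\label{sec:spec}

\subsection{Linearization}
Let $\cD$ be the set of $\varphi\in C_c^\infty([0,\infty))$ that are constant near $0$, and let $\cD_0\triangleq\{\varphi\in\cD:\int\varphi=0\}$. For $y>0$ define
\[
\cA_0\varphi(y)\triangleq c_*y^{1-\alpha}\varphi'(y),\qquad
\cA\varphi(y)\triangleq\cA_0\varphi(y)-2c_\alpha\int_0^\infty\big(|x-y|^{-\alpha}-(x+y)^{-\alpha}\big)\varphi'(x)\,\dd x.
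\]
If $\varphi\in\cD_0$, then $\int x\varphi'\,\dd x=0$. Hence $\cA\varphi(y)$ is $O(y^{-3-\alpha})$ at infinity. It is also $O(y)$ at the origin.

\begin{lemma}\label{lem:lin}
Let $\delta_n\to0$ and $\kappa_n=\delta_n^{1/\gamma}$. Let $(\theta_n,u_n)$ be $\kappa_n$-solutions on $[0,T]$ with $\cE(\theta_n(0))\leqslant\delta_n$. Then $u_n\to B$ locally uniformly in $[0,T]\times\overline\HH$. Along a subsequence, for every $t\in[0,T]$,
\[
\mu_n(t)\triangleq\frac{S-\theta_n(t)}{2\sqrt{\delta_n}}\ \rightharpoonup\ f(t,x_2)\,\delta_{\{x_1=0\}}
\]
as measures on $\overline\HH$. The function $f$ is weakly continuous in time, it satisfies $\int_0^Lf^2\leqslant CL^{3+2\gamma}$ for $L\geqslant1$, and
\begin{equation}\label{lin}
\frac{\dd}{\dd t}\int_0^\infty f\varphi=\int_0^\infty f\,\cA\varphi,\qquad\forall\,\varphi\in\cD_0.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:apriori} and \eqref{mass}, for $L\geqslant1$ and all $t$,
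\begin{equation}\label{mu}
\int_0^L\!\Big(\int_{-L}^L|\mu_n|\,\dd x_1\Big)^2\dd x_2\leqslant CL^{3+2\gamma},\quad
\int_{Q_L}|\mu_n|\leqslant CL^{2+\gamma},\quad
\int_{Q_L}|x_1\mu_n|\leqslant C\sqrt{\delta_n}\,L^{3+2\gamma}.
\end{equation}
In particular $\eta_n=S-\theta_n$ is bounded and tends to $0$ in $L^1_{\rm loc}$, uniformly in time. By \eqref{Jest}, $V[\eta_n]\to0$ locally uniformly, and so $u_n\to B$.

Let $\varphi\in C_c^\infty(\overline\HH)$. We have $B_1=0$ on the axis, $J_1=-\partial_{x_2}G$, and $G=0$ on the wall. Therefore \eqref{ident} gives
\[
\frac{\dd}{\dd t}\int\mu_n\varphi=\int\mu_n\,(u_n\cdot\nabla\varphi+2\Xi)+O\big(\kappa_n/\sqrt{\delta_n}\big),
\]
where
\[
\Xi(y)\triangleq-\int_0^\infty\partial_2\varphi(0,s)\,G(se_2,y)\,\dd s+J_1(0,y)\mathbf 1_{|y|>1}\int_0^\infty\varphi(0,s)\,\dd s.
\]
The function $\Xi$ is bounded, and it is $O(|y|^{-2-\alpha})$ by \eqref{Jest}. By \eqref{mu}, the functions $t\mapsto\int\mu_n\varphi$ are uniformly Lipschitz. This gives convergence for every $t$ along a subsequence. The form of the limit and its bound follow from \eqref{mu}.

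Finally, take the test function $\varphi(x_2)\chi(|x_1|)$ with $\varphi\in\cD_0$. Then $\Xi$ is continuous, and $B\cdot\nabla\varphi+2\Xi=\cA\varphi$ on the axis. Passing to the limit gives \eqref{lin}.
\end{proof}

\subsection{Analysis of the symbol}
We use the Mellin transform $\widehat\varphi(z)\triangleq\int_0^\infty\varphi(x)x^z\dd x$, for which
\begin{equation}\label{planch}
\int_0^\infty|\varphi|^2x^{2s+1}\dd x=\frac1{2\pi}\int_\RR|\widehat\varphi(s+i\tau)|^2\dd\tau.
\end{equation}
For $-2<\re z<\alpha$ set
\[
I(z)\triangleq\int_0^\infty\big(|1-y|^{-\alpha}-(1+y)^{-\alpha}\big)y^z\dd y,\qquad m(z)\triangleq1-\frac{I(z)}{I(0)}.
\]
Three Beta integrals, computed for $-1<\re z<\alpha-1$, give the meromorphic continuation
\begin{equation}\label{IGamma}
I(z)=\Gamma(1-\alpha)\Big(\frac{\Gamma(z+1)}{\Gamma(z+2-\alpha)}+\frac{\Gamma(\alpha-1-z)}{\Gamma(-z)}\Big)-\frac{\Gamma(z+1)\Gamma(\alpha-1-z)}{\Gamma(\alpha)}.
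\end{equation}
In particular,
\begin{equation}\label{I02}
I(0)=\frac2{1-\alpha},\qquad I(2)=\frac4{(1-\alpha)(2-\alpha)(3-\alpha)}<I(0).
\end{equation}
Thus $c_*=2c_\alpha I(0)$. By Fubini's theorem,
\begin{equation}\label{mult}
\widehat{\cA\varphi}=m\,\widehat{\cA_0\varphi},\qquad\varphi\in\cD_0.
\end{equation}
This holds first for $-2<\re z<\alpha$, and then for $-2<\re z<2+\alpha$ by analytic continuation.

\begin{lemma}\label{lem:Lambda}
There is a function $\Lambda$, holomorphic in $\Sigma\triangleq\{\frac\alpha2-2<\re z<2-\frac\alpha2\}$, with the following properties.
\begin{enumerate}[\rm(i)]
\item $\Lambda(z)=m(z)\Lambda(z-\alpha)$ whenever $z$ and $z-\alpha$ belong to $\Sigma$.
\item On every closed substrip of $\Sigma$, the quotient $|\Lambda(z)|\big/\big|\frac z{z+3}\big|$ lies between two positive constants.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: zeros and poles of $m$.} On $(0,1)$ we have $(1-y)^{-\alpha}-(1+y)^{-\alpha}=\sum_{n\geqslant0}e_ny^{2n+1}$, with $0<e_n\leqslant C(n+1)^{\alpha-1}$. Changing $y$ into $1/y$ on $(1,\infty)$, we find
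\[
I(z)=\sum_{n\geqslant0}e_n\Big(\frac1{2n+2+z}+\frac1{2n+\alpha-z}\Big)=\sum_{n\geqslant0}\frac{2e_na_n}{a_n^2-\zeta^2},
\]
where $a_n\triangleq2n+1+\frac\alpha2$ and $\zeta\triangleq z+1-\frac\alpha2$. So $\im I$ has the sign of $\im\zeta^2$. As a function of real $\zeta^2$, $I$ has a positive derivative on $(-\infty,a_0^2)$ and on $(a_0^2,a_1^2)$. The value $z=2$ corresponds to a point of the second interval.

In view of \eqref{I02}, we conclude that in the strip $\Sigma'\triangleq\{\alpha-2<\re z<2\}$ the function $m$ has a simple zero at $0$, a simple pole at $\alpha$, and no other zero or pole. Moreover $m>0$ on the line $\re z=\frac\alpha2-1$, where $\zeta^2\leqslant0$. By \eqref{IGamma} and Stirling's formula, uniformly on closed substrips,
\begin{equation}\label{stir}
I(s+i\tau)=2\Gamma(1-\alpha)\sin(\tfrac{\pi\alpha}2)|\tau|^{\alpha-1}+O(|\tau|^{\alpha-2}),\qquad|\tau|\to\infty.
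\end{equation}

\textbf{Step 2: the difference equation.} The function
\[
m_0(z)\triangleq m(z)\,\frac{\alpha-z}{-z}\,\frac{z+3}{z+3-\alpha}
\]
is holomorphic and has no zero in $\Sigma'$. On the line $\re z=\frac\alpha2-1$, we have $m>0$ and the four linear factors have positive real part. Hence $m_0=e^h$, where $h$ is holomorphic in $\Sigma'$ and tends to $0$ at both ends of the strip. The rational factor is $1+O(|z|^{-2})$. So \eqref{stir} gives $h=O(|\tau|^{\alpha-1})$ and $\im h=O(|\tau|^{\alpha-2})$. In particular, $\im h$ is integrable on vertical lines.

Let $q$ be a primitive in $\Sigma$ of
\[
q'(z)\triangleq\frac\pi{2\alpha^2}\int_\RR\frac{h(z+\frac\alpha2+is)}{\cosh^2(\pi s/\alpha)}\,\dd s.
\]
We integrate $h(w)/\sin^2(\pi(w-z)/\alpha)$ over the boundary of the strip $|\re(w-z)|\leqslant\frac\alpha2$. The residue theorem gives $q'(z)-q'(z-\alpha)=h'(z)$. Since $q'$ and $h$ tend to $0$ at infinity, it follows that $q(z)-q(z-\alpha)=h(z)$.

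On closed substrips, $q'$ is bounded and $\partial_\tau\re q=-\im q'$ is integrable in $\tau$. So $\re q$ is bounded there, and $\Lambda(z)\triangleq\frac z{z+3}e^{q(z)}$ has the required properties.
\end{proof}

\subsection{Decay at the corner}
Let $\cH\triangleq L^2\big((0,\infty),(1+x)^{3+\alpha}\dd x\big)$. For the pairing $\langle f,\varphi\rangle=\int f\varphi$, its dual is $\cH'=L^2\big((0,\infty),(1+x)^{-3-\alpha}\dd x\big)$. As $2\gamma<\alpha$, the function $f$ of Lemma \ref{lem:lin} satisfies $\|f(t)\|_{\cH'}\leqslant C$.

\begin{proposition}\label{prop:decay}
Let $f:[0,T]\to\cH'$ be a weakly continuous solution of \eqref{lin}. For every $t\in[1,T]$ there is a constant $p(t)$ such that
\[
\int_0^\infty|f(t,x)-p(t)|^2x^{-3-\alpha}\dd x\leqslant C\|f(t)\|_{\cH'}^2.
\]
\end{proposition}

\begin{proof}
Let $b\triangleq1+\frac\alpha2$. By \eqref{planch}, the norm of $\cH$ is equivalent to the $L^2$ norm of the Mellin transform on the two lines $\re z=-\frac12$ and $\re z=b$. Since $\alpha<1$, the strip $-\frac12-\alpha\leqslant\re z\leqslant b$ is contained in $\Sigma$.

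\textbf{Step 1: more test functions.} Let $Y\triangleq\{\varphi\in\cH\cap H^1_{\rm loc}(0,\infty):\cA_0\varphi\in\cH\}$, with the graph norm. The set $\cD$ is dense in $Y$. Indeed, one replaces $\varphi$ by $\varphi(\max(x,e))$, along a sequence $e\to0$ with $e|\varphi(e)|^2\to0$. One then cuts off at infinity and mollifies.

Since $\cH\subset L^1$, the set $\cD_0$ is dense in $Y_0\triangleq\{\varphi\in Y:\int\varphi=0\}$. The symbol $m$ is bounded on the two lines, so \eqref{mult} shows that $\cA$ extends continuously from $Y_0$ to $\cH$. Hence \eqref{lin} holds for all $\varphi\in Y_0$, and \eqref{mult} remains true on the two lines.

\textbf{Step 2: conjugation.} For $\psi\in\cD$, the function $\Psi(z)\triangleq\widehat{x\psi'}(z)=-(z+1)\widehat\psi(z)$ is entire and decays rapidly in vertical strips. Define $\cT\psi$ by $\widehat{\cT\psi}\triangleq\Lambda\widehat\psi$. The inversion may be performed on any line with $-\frac12\leqslant\re z\leqslant b$. Thus $\cT$ extends to a bounded operator on $\cH$. We have $\int\cT\psi=0$ because $\Lambda(0)=0$.

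The transform of $x(\cT\psi)'$ is $\Lambda\Psi$, which is holomorphic in all of $\Sigma$. Shifting the contour, we get
\[
\widehat{\cA_0\cT\psi}(z)=c_*\Lambda(z-\alpha)\Psi(z-\alpha)=\Lambda(z-\alpha)\,\widehat{\cA_0\psi}(z),\qquad-\tfrac12\leqslant\re z\leqslant b.
\]
Therefore $\cT\psi\in Y_0$. By \eqref{mult} and Lemma \ref{lem:Lambda}(i), $\cA\cT\psi=\cT\cA_0\psi$. It follows that $\tilde f\triangleq\cT^*f\in\cH'$ satisfies
\[
\frac{\dd}{\dd t}\langle\tilde f,\psi\rangle=\langle\tilde f,\cA_0\psi\rangle,\qquad\forall\,\psi\in\cD.
\]
In the variable $\xi=x^\alpha$ we have $\cA_0=\alpha c_*\partial_\xi$. Write $\tilde f\,\dd x=F\,\dd\xi$ and extend $F$ by zero to $\xi<0$. Then $F$ is locally integrable, and $\partial_tF+\alpha c_*\partial_\xi F=0$ holds against all test functions that are constant near $0$. By dominated convergence it holds against all test functions on $\RR$. Consequently,
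\begin{equation}\label{vac}
\tilde f(t,x)=0\quad\text{for }x^\alpha<\alpha c_*t.
\end{equation}

\textbf{Step 3: conclusion.} Let $\varphi\in C_c^\infty(0,\infty)$ have zero integral. By Lemma \ref{lem:Lambda}(ii), $\widehat\varphi/\Lambda$ is holomorphic in $\Sigma$ and decays rapidly. So $\varphi=\cT\psi$ for some $\psi\in\cH$, and $\|x^{b+1/2}\psi\|_{L^2}\leqslant C\|x^{b+1/2}\varphi\|_{L^2}$. For $t\geqslant1$, \eqref{vac} yields
\[
|\langle f(t),\varphi\rangle|=|\langle\tilde f(t),\psi\rangle|\leqslant C\|f(t)\|_{\cH'}\|x^{b+1/2}\varphi\|_{L^2}.
\]
By the Hahn--Banach theorem there is $f_1$, with $\|x^{-b-1/2}f_1\|_{L^2}\leqslant C\|f(t)\|_{\cH'}$, such that $f(t)-f_1$ annihilates all these $\varphi$. Hence $f(t)-f_1$ is constant. Since $2b+1=3+\alpha$, the proof is complete.
\end{proof}

\section{Formation of the shock}\label{sec:proof}

\subsection{Proof of Proposition \ref{prop:step}}
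The number $\rho$ will be fixed in Step 3, in terms of $\alpha$ only. Suppose that the conclusion fails for a sequence of solutions with $\delta=\delta_n\to0$. We apply Lemma \ref{lem:lin} and drop the index $n$. By Proposition \ref{prop:decay}, for $t\in[T-1,T]$,
\begin{equation}\label{fdecay}
\int_0^L|f(t)-p(t)|^2\leqslant CL^{3+\alpha}\quad\text{for all }L>0,\qquad|p(t)|\leqslant C.
\end{equation}
The convergence to $f$ is only weak, and it does not see the mixing of the two phases near the front. We must therefore transfer \eqref{fdecay} to the nonlinear moment.

\medskip
\textbf{Step 1: a differential inequality at scale $r$.} Fix $r\in(0,\frac18]$ and let $\varphi(x_2)\triangleq\chi(x_2/r)$. Throughout this step $t\in[T-1,T]$. By Lemma \ref{lem:barrier}, for large $n$ we have $\theta=S$ on $\{\frac r2\leqslant|x_1|\leqslant1,\ x_2\leqslant1\}$. For $|P|\leqslant\frac r2$ set
\begin{equation}\label{NP}
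N(t,P)\triangleq\int_{Q_1}(x_1-P)\big(S(x-Pe_1)-\theta\big)\varphi\,\dd x=\int_{Q_1}x_1\eta\varphi\,\dd x-P\int_{Q_1}\eta\varphi\,\dd x+P^2\int_0^\infty\varphi.
\end{equation}
The first integrand is nonnegative. The minimum $N_r(t)$ of this quadratic polynomial is attained at
\[
P_r(t)=\frac{\int_{Q_1}\eta\varphi\,\dd x}{2\int\varphi}=O_r(\sqrt\delta),\qquad\text{and}\qquad\frac{P_r(t)}{\sqrt\delta}\to\bar f(t)\triangleq\frac{\int f\varphi}{\int\varphi}.
\]
Put $\tilde\eta(x)\triangleq S(x)-\theta(t,x+P_re_1)$. This function satisfies \eqref{sign}. Within $Q_{6r}$ it is supported in $\{|x_1|\leqslant r\}$. Moreover
\begin{equation}\label{zero}
\int_{Q_{2r}}\tilde\eta\varphi\,\dd x=0,\qquad N_r=\int_{Q_{2r}}x_1\tilde\eta\varphi\,\dd x.
\end{equation}
The function $N_r$ is Lipschitz, and $N_r'=\partial_tN(t,P_r)$. We apply \eqref{ident}, centred at $P_re_1$, with a cut-off in $x_1$ that varies only where $\theta=S$. This gives
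\[
N_r'=\int_{Q_{2r}}\tilde\eta\varphi\,u_1(x+P_re_1)\,\dd x+\int_{Q_{2r}}x_1\tilde\eta\,\varphi'\,u_2(x+P_re_1)\,\dd x.
\]
We know that $\varphi'\leqslant0$, $B_2\geqslant0$, $u\to B$ and $\int_{Q_{2r}}x_1\tilde\eta\leqslant C_r\delta$. Hence the last integral is at most $o(\delta)$, uniformly in $t$.

In the first integral, $u_1(x+P_re_1)$ equals $B_1(x)-V_1[\tilde\eta](x)+O(\kappa)$ up to a function of $t$ alone. By \eqref{zero}, functions of $t$ alone do not contribute. Let $k_r\triangleq k\,\chi\big(2(x_2+y_2)/r\big)$, and note that $\varphi(x_2)=1$ on the support of $k_r$. Then the first integral equals
\begin{equation}\label{dec}
\int_{Q_{2r}}\varphi\tilde\eta B_1\,\dd x+\iint_{Q_{6r}^2}k_r(x,y)\tilde\eta(x)\tilde\eta(y)\,\dd x\,\dd y+\mathcal Q(\tilde\eta)+O(\kappa),
\end{equation}
where
\begin{align*}
\mathcal Q(\tilde\eta)\triangleq{}&\iint_{Q_{6r}^2}\Big(\varphi(x_2)(k-k_r)-\tfrac12\big(\varphi(x_2)-\varphi(y_2)\big)a\Big)\tilde\eta(x)\tilde\eta(y)\,\dd x\,\dd y\\
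&-\iint_{Q_{2r}\times(\HH\setminus Q_{6r})}\varphi(x_2)\big(J_1(x,y)-J_1(0,y)\big)\tilde\eta(x)\tilde\eta(y)\,\dd x\,\dd y.
\end{align*}
Now use \eqref{key} with $n=k_r$. Since $k-k_r\geqslant k\mathbf 1_{y_2\geqslant r}$, the sum of the first two terms of \eqref{dec} is at most
\[
-4\int_{Q_{2r}}\varphi|\tilde\eta|\int_0^{|x_1|}g(s,x_2+r)\,\dd s\,\dd x\leqslant-cr^{-\alpha}N_r.
\]
We have shown that
\begin{equation}\label{ODE}
N_r'\leqslant-cr^{-\alpha}N_r+\mathcal Q(\tilde\eta)+o(\delta).
\end{equation}

\textbf{Step 2: the source term.} The first kernel in $\mathcal Q$ is bounded by $Cr^{-1}|x_2-y_2|^{-\alpha}$, and the second by $Cr|y|^{-2-\alpha}$. The functions $\tilde\eta/(2\sqrt\delta)$ satisfy \eqref{mu} with constants $C_r$. For each $t$ they converge to $(f-\bar f)\delta_{\{x_1=0\}}$. In particular $|\mathcal Q(\tilde\eta)|\leqslant C_r\delta$.

By \eqref{mu} and Schur's test, the following regions contribute an arbitrarily small amount to $\mathcal Q(\tilde\eta)/\delta$, uniformly in $n$: a thin neighbourhood of $\{x_2=y_2\}$, thin neighbourhoods of the sides and tops of the boxes, and the region where $|y|$ is large. Elsewhere the kernels are continuous. Thus $\mathcal Q(\tilde\eta)/(4\delta)$ converges to the same quadratic form evaluated at the limit measure.

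By \eqref{fdecay} we have $r|\bar f-p|^2\leqslant Cr^{3+\alpha}$. Hence $\int_0^L|f-\bar f|^2\leqslant CL^{3+\alpha}$ for all $L\geqslant r$. Schur's test for the first kernel and a dyadic summation for the second give
\[
\limsup_{n\to\infty}\frac{|\mathcal Q(\tilde\eta(t))|}\delta\leqslant Cr^{-\alpha}r^{3+\alpha}+Cr\cdot r^{2+\frac\alpha2}\cdot r^{-\frac\alpha2}\leqslant Cr^3.
\]
We also have $N_r(T-1)\leqslant N(T-1,0)\leqslant C\delta$. Integrating \eqref{ODE} and using dominated convergence, we obtain
\[
\limsup_{n\to\infty}\frac{N_r(T)}\delta\leqslant Ce^{-cr^{-\alpha}}+Cr^{3+\alpha}\leqslant Cr^{3+\alpha}.
\]

\textbf{Step 3: conclusion.} Let $P\triangleq\sqrt\delta\,p(T)$, which does not depend on $r$. Since $N(T,P)=N_r(T)+(P-P_r(T))^2\int\varphi$, we get $\limsup N(T,P)/\delta\leqslant Cr^{3+\alpha}$. We use this for the finitely many dyadic $r\in[\rho,\frac18]$. For larger $r$ we use Lemma \ref{lem:apriori}, \eqref{mass}, and the algebraic identity \eqref{NP} written on $Q_{r+1}$ with weight $1$. Altogether, for large $n$,
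\[
\int_{Q_r}x_1\big(S(x)-\theta(T,x+Pe_1)\big)\,\dd x\leqslant C_1\delta\,r^{3+2\gamma}\qquad\text{for all }r\geqslant\rho,
\]
where $C_1$ depends only on $\alpha$. After rescaling, this reads $\cE\big(\theta(T,Pe_1+\rho\,\cdot)\big)\leqslant C_1\rho^{2\gamma}\delta$.

Fix $\rho\leqslant\frac18$ such that $C_1\rho^{2\gamma}\leqslant1$, $K\rho\leqslant\frac12$ and $\rho^\alpha\leqslant\frac12$. Since $P\to0$, Lemma \ref{lem:barrier} with $e=\rho/2$ gives the plateau condition at scale $\rho$. So $\theta(T,Pe_1+\rho\,\cdot)$ is $\delta$-flat for large $n$, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:main}}
By rescaling time we may assume that $A=1$. Let $M\triangleq\|\theta_0\|_{L^\infty}\geqslant\frac12$. We choose first $\delta\leqslant\delta_0$, which fixes $\kappa=\delta^{1/\gamma}$, then $\eps$, and finally $c_0$, each sufficiently small. Note that \eqref{H3} gives $\ell\leqslant\ell^\alpha\leqslant2c_0d$. All the times below are at most $\ell^\alpha$, and the velocity is bounded by $C_\bD M$. So displacements are at most $C_\bD c_0d$.

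\medskip
\textbf{Step 1: reduction to the half-plane.} Set
\[
\beta_1(s)\triangleq\max\big(-1,\min(1,\tfrac s{1-\eps})\big),\qquad\beta_2(s)\triangleq(|s|-1-\eps)_+,\qquad\vartheta\triangleq\theta_{\beta_1}.
\]
Then $|\vartheta|\leqslant1$. Since $|s-\beta_1(s)|\leqslant\eps+\beta_2(s)$, we also have $|\theta-\vartheta|\leqslant\eps+\theta_{\beta_2}$.

The function $\theta_{\beta_2}\geqslant0$ vanishes initially in $\Phi(Q_d)$, by \eqref{H1}. Testing with $(d-C_\bD Mt-\max(|x_1|,x_2))_+$ in the chart shows that it vanishes in $\Phi(Q_{d/2})$ at all the times considered. Thus
\begin{equation}\label{close}
|\theta-\vartheta|\leqslant\eps\quad\text{in }\Phi(Q_{d/2}).
\end{equation}
From now on $u$ stands for $u[\theta]$, which is continuous in $(t,x)$. Write $\theta$ as the sum of $\vartheta$, of $(\theta-\vartheta)\mathbf 1_{\Phi(Q_{d/2})}$, and of a term bounded by $3M$ that vanishes in $\Phi(Q_{d/2})$. By Lemma \ref{lem:split} and \eqref{Vest}, the field $v\triangleq u-U[\vartheta^\sharp]$ satisfies
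\begin{equation}\label{vfin}
|v(t,pe_1+x)-v(t,pe_1)|\leqslant\big(2\omega(r)+C\eps\big)r^{1-\alpha}+C_\bD Md^{-\alpha}r
\end{equation}
for $|p|,r\leqslant d/8$ and $x\in\overline{Q_r}$.

\medskip
\textbf{Step 2: the iteration.} Take any $R_0\in[\eps^{1/2}\ell,2^{1/\alpha}\eps^{1/2}\ell]$, and set
\[
R_j\triangleq\rho^jR_0,\qquad t_0\triangleq0,\qquad t_{j+1}\triangleq t_j+TR_j^\alpha,\qquad t_\infty\triangleq\frac{TR_0^\alpha}{1-\rho^\alpha}.
\]
As $R_0$ varies, $t_\infty$ covers an interval $[t_*,2t_*]$, and $2t_*\leqslant\ell^\alpha$ for small $\eps$. It suffices to prove \eqref{jump} at $t=t_\infty$.

We construct points $p_j$, with $p_0=0$, such that $\vartheta^\sharp(t_j,p_je_1+R_j\,\cdot)$ is $\delta$-flat. For $j=0$, by \eqref{H2}, this function equals $S$ on $\{\eps^{1/4}\leqslant|x_1|\leqslant\eps^{-1/4},\ x_2\leqslant\eps^{-1/4}\}$. Its excess is at most $2\eps^{\gamma/2}$, so it is $\delta$-flat for small $\eps$.

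Suppose that $p_j$ has been found, and write $R=R_j$. By Peano's theorem there is a solution $q_j$ on $[t_j,t_\infty]$ of
\begin{equation}\label{frame}
q_j'=u_1(t,q_je_1)-R^{1-\alpha}V_1\big[\vartheta^\sharp(t,q_je_1+R\,\cdot)\big](0),\qquad q_j(t_j)=p_j.
\end{equation}
Its speed is at most $C_\bD M$. For $t=t_j+R^\alpha s$ define
\[
\Theta_j(s,y)\triangleq\vartheta^\sharp\big(t,q_j(t)e_1+Ry\big),\qquad\tilde u_j(s,y)\triangleq R^{\alpha-1}\big(u(t,q_j(t)e_1+Ry)-q_j'(t)e_1\big).
\]
Here $s$ ranges over an interval $[0,T']$ with $T\leqslant T'\leqslant2T$, and $\Theta_j$ is transported by $\tilde u_j$. By \eqref{frame} and the homogeneity of $J$,
\[
\tilde u_j(s,y)-V[\Theta_j](s,y)=R^{\alpha-1}\big(v(t,q_je_1+Ry)-v(t,q_je_1)\big).
\]
We apply \eqref{vfin} with $r=R/\kappa$ and use \eqref{H3}. In $Q_{1/\kappa}$ the last quantity is at most
\[
\kappa^{\alpha-1}\big(2\omega(\ell/\kappa)+C\eps\big)+C_\bD c_0\kappa^{-1}\leqslant\kappa,
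\]
by the choice of $\eps$ and $c_0$. So $(\Theta_j,\tilde u_j)$ is a $\kappa$-solution. Proposition \ref{prop:step} provides $p_{j+1}=q_j(t_{j+1})+R_jP$ with $|P|\leqslant1$. Throughout the construction,
\[
|q_j|\leqslant C_\bD M\ell^\alpha+\sum_iR_i\leqslant\frac d8,
\]
which justifies the use of \eqref{vfin}.

\medskip
\textbf{Step 3: the profile at time $t_\infty$.} Let $y\triangleq(q_{j+1}-q_j)/R_j$. At time $t_{j+1}$ we have $|y|\leqslant1$. By \eqref{frame} and \eqref{Vest}, as long as $|y|<1/\kappa$,
\[
\Big|\frac{\dd y}{\dd s}\Big|\leqslant|\tilde u_j(s,ye_1)|+C\leqslant C(1+|y|)^{1-\alpha}.
\]
Hence $|y|\leqslant C$ up to time $t_\infty$, provided that $\delta$ is small. So $q_j(t_\infty)$ converges to some $p$, and $|q_j(t_\infty)-p|\leqslant CR_j$.

By Lemma \ref{lem:apriori}, the excess of $\Theta_j$ at the final time is at most $C\delta$. With $L\triangleq\delta^{-1/4}$, we deduce from \eqref{mass} that
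\[
\int_{Q_L}\big|\vartheta^\sharp(t_\infty,pe_1+R_jy)-S(y)\big|\,\dd y\leqslant C\sqrt\delta\,L^{2+\gamma}+CL\leqslant C\delta^{1/4}L^2.
\]
Every small $r$ lies in some interval $[\rho LR_j,LR_j]$. Therefore the average of $|\vartheta^\sharp(t_\infty,pe_1+\cdot)-S|$ over $Q_r$ is at most $C\delta^{1/4}$. By \eqref{close}, we obtain \eqref{jump} as soon as $C\delta^{1/4}+\eps\leqslant\sigma$.

Finally, the average of $|\lambda-S|$ over $Q_r$ is at least $1$ for every constant $\lambda$. Since $\sigma<1$, the function $\theta(t_\infty)$ is not continuous at $\mathbf c(p)$. \qed

\subsection{Proof of Corollary \ref{cor:gen}}
Take $\sigma=\frac12$. Let $\theta_0\in C(\overline\bD)$ vanish at a boundary point, which we use as the base point. Multiplying $\theta_0$ by a cut-off, we may assume that it vanishes in $\Phi(Q_d)$ for some $d>0$. This changes $\theta_0$ by an arbitrarily small amount in $C(\overline\bD)$. If $\theta_0$ is Lipschitz, the change is also arbitrarily small in $C^\beta$.

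Let $\phi\in C_c^\infty(\RR^2)$ satisfy $|\phi|\leqslant1$ and $\phi=\pm1$ on $\{\eps\leqslant\pm x_1\leqslant1,\ 0\leqslant x_2\leqslant1\}$. Let $\beta<\beta'<\alpha$ and $A\triangleq\ell^{\beta'}$. For small $\ell$, the datum $\theta_0+A\phi(\Phi^{-1}(\cdot)/\ell)$ satisfies \eqref{H1}--\eqref{H3} strictly, and $\ell^\alpha/A<\tau$. It therefore belongs to $\mathcal B_\tau$. The added term is $O(\ell^{\beta'-\beta})$ in $C^\beta$.

Since $\mathcal B_\tau$ is open and Lipschitz functions are $C^\beta$ limits of polynomials, we obtain (i). Every element of $\mathcal U$ has a zero on $\partial\bD$, so $\mathcal B_\tau\cap\mathcal U$ is dense in $\mathcal U$. Baire's theorem applied to $\bigcap_n\mathcal B_{1/n}$ gives (ii). \qed

\section{Regular solutions}\label{sec:LWP}

In this section we prove Theorem \ref{thm:LWP}. Constants may now depend on $\bD$. Let $F$ be a conformal map from the unit disc $\DD$ onto $\bD$. The function $w\triangleq|F'|^2$ is real analytic and positive near $\overline\DD$. We identify functions on $\bD$ with their pull-backs by $F$. Then \eqref{gSQG} becomes $w\,\partial_t\theta+\nabla^\perp\psi\cdot\nabla\theta=0$, with $\psi=\psi[\theta]$ and
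\begin{equation}\label{res}
\psi[f]\triangleq\frac{\sin(\frac{\pi\alpha}2)}\pi\int_0^\infty\lambda^{\frac\alpha2-1}v_\lambda\,\dd\lambda,\qquad(\lambda w-\Delta)v_\lambda=wf,\qquad v_\lambda|_{\partial\DD}=0.
\end{equation}
For $f\in C(\overline\DD)$, the maximum principle and the Laplace transform of \eqref{heat} give $v_\lambda\in C^1(\overline\DD)$ and
\begin{equation}\label{resest}
\lambda\|v_\lambda\|_{L^\infty}\leqslant\|f\|_{L^\infty},\qquad\|\nabla v_\lambda\|_{L^\infty}\leqslant C(1+\lambda)^{-\frac12}\|f\|_{L^\infty}.
\end{equation}

\subsection{Function spaces}
We use the generators of the M\"obius group of $\DD$. In complex notation, these are the vector fields
\[
Z_0\triangleq iz,\qquad Z_1\triangleq1-z^2,\qquad Z_2\triangleq i(1+z^2).
\]
With $\td\triangleq1-|x|^2$, direct computations give
\begin{equation}\label{Zid}
\begin{gathered}
Z_0\td=0,\qquad Z_1\td=-2x_1\td,\qquad Z_2\td=-2x_2\td,\qquad\Delta Z_j=(Z_j+\dv Z_j)\Delta,\\
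\td\,\partial_1=Z_1+2x_2Z_0,\qquad\td\,\partial_2=Z_2-2x_1Z_0,\qquad\det(Z_1,Z_2)=\td\,(1+|x|^2).
\end{gathered}
\end{equation}
So these fields are tangent to the circle and generate all smooth tangent fields.

For a word $I$ of length $|I|$ in the letters $0,1,2$, let $Z^I$ be the corresponding product of the $Z_j$. Let $f\in C^\infty(\DD)$ be such that every $Z^If$ extends continuously to $\overline\DD$. We attach to $f$ the formal series
\[
[f](\tau)\triangleq\sum_{k\geqslant0}\frac{\tau^k}{k!}\max_{|I|=k}\|Z^If\|_{L^\infty}.
\]
The Banach space $X_\tau$ is defined by the norm $\|f\|_\tau\triangleq[f](\tau)+[f]'(\tau)$. By the Cauchy estimates, a function that is real analytic near $\overline\DD$ belongs to $X_\tau$ for small $\tau$.

We write $\ll$ for the coefficientwise order between series. The Leibniz rule $Z^I(fg)=\sum_{I'\subset I}Z^{I'}f\,Z^{I\setminus I'}g$, where the sum runs over subwords, yields
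\begin{equation}\label{alg}
[fg]\ll[f][g],\qquad[Z_jf]\ll[f]'.
\end{equation}
Below, $\mathsf b$ denotes various series with nonnegative coefficients and positive radius of convergence. They depend only on $\bD$ and $\alpha$.

\begin{lemma}\label{lem:ell}
The function $\phi[f]\triangleq\psi[f]/\td$ satisfies $[\phi[f]]\ll\mathsf b\,[f]$.
\end{lemma}

\begin{proof}
Fix $\lambda>0$ and write $v=v_\lambda$. Let $\tilde Z_j\triangleq Z_j+\dv Z_j$. By \eqref{Zid}, $-\Delta Z^Iv=\tilde Z^I\big(w(f-\lambda v)\big)$. Expanding the right-hand side, we get
\[
(\lambda w-\Delta)Z^Iv=wf_I,\qquad f_I\triangleq Z^If+\sum_{\emptyset\neq I'\subset I}\frac{\tilde Z^{I'}w}w\,Z^{I\setminus I'}(f-\lambda v).
\]
We claim that $Z^Iv$ belongs to $C^1(\overline\DD)$ and vanishes on the circle. Suppose this is true for all shorter words. Then $f_I$ is continuous on $\overline\DD$. Moreover $Z^Iv$ is continuous on $\overline\DD$ and vanishes on the circle, because the fields are tangent. By the maximum principle, $Z^Iv$ is the solution of the resolvent problem with source $f_I$. This proves the claim, and \eqref{resest} applies to $Z^Iv$.

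Let $\mathsf F\triangleq\sum_k\frac{\tau^k}{k!}\max_{|I|=k}\|f_I\|_{L^\infty}$. By \eqref{resest}, $\lambda[v]\ll\mathsf F$. Analyticity gives $|\tilde Z^{I}w|\leqslant C^{|I|}|I|!\,w$. Hence
\[
\mathsf F\ll[f]+\mathsf b_0\,([f]+\mathsf F),\qquad\mathsf b_0\triangleq\sum_{j\geqslant1}(C\tau)^j.
\]
As $\mathsf b_0$ has no constant term, induction on the coefficients gives $\mathsf F\ll\frac{1+\mathsf b_0}{1-\mathsf b_0}[f]$, uniformly in $\lambda$.

The integral $\int_0^\infty\lambda^{\alpha/2-1}(1+\lambda)^{-1/2}\dd\lambda$ is finite because $0<\alpha<1$. By \eqref{res} and \eqref{resest}, each $Z^I\psi[f]$ belongs to $C^1(\overline\DD)$ and vanishes on the circle, and
\[
\sum_k\frac{\tau^k}{k!}\max_{|I|=k}\|\nabla Z^I\psi[f]\|_{L^\infty}\ll\mathsf b\,[f].
\]
Thus $Z^I\psi[f]/\td$ is continuous on $\overline\DD$ and bounded by $\|\nabla Z^I\psi[f]\|_{L^\infty}$. By \eqref{Zid}, $\td\,Z^I(1/\td)$ is a polynomial bounded by $C^{|I|}|I|!$ on $\DD$. The Leibniz rule concludes the proof.
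\end{proof}

\subsection{Proof of Theorem \ref{thm:LWP}}
Write $\psi=\td\,\phi$ and use \eqref{Zid} together with $\nabla^\perp\td=-2Z_0$. The equation takes the form $\partial_t\theta=\mathfrak B(\theta,\theta)$, where
\[
\mathfrak B(f,g)\triangleq\frac1w\Big(2\phi[f]\,Z_0g-\frac{Z_1\phi[f]\,Z_2g-Z_2\phi[f]\,Z_1g}{1+|x|^2}\Big).
\]
By \eqref{alg} and Lemma \ref{lem:ell}, $[\mathfrak B(f,g)]\ll\mathsf b\,([f]+[f]')[g]'$. For $\tau'<\tau$, convexity gives $[f]''(\tau')\leqslant[f]'(\tau)/(\tau-\tau')$. Hence there is $\tau_0>0$ such that
\begin{equation}\label{CK}
\|\mathfrak B(f,g)\|_{\tau'}\leqslant\frac C{\tau-\tau'}\|f\|_\tau\|g\|_\tau,\qquad0<\tau'<\tau\leqslant\tau_0.
\end{equation}
Theorem \ref{thm:CK} gives local existence and uniqueness.

A regular solution is continuous on $\overline\bD$ and of class $C^1$ inside. Its velocity is continuous and tangent to the boundary. So $\beta(\theta)$ is transported by $u$ for every Lipschitz $\beta$, and $\theta$ is admissible. Under \eqref{H1}--\eqref{H3}, Theorem \ref{thm:main} shows that it cannot be defined on $[0,t_*]$. \qed

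\section{Appendix}

We have used the abstract Cauchy--Kovalevskaya theorem of Nirenberg and Nishida \cite{Ni} in the following special case.

\begin{theorem}\label{thm:CK}
Let $(X_\tau)_{0<\tau\leqslant\tau_0}$ be Banach spaces with $X_\tau\subset X_{\tau'}$ and $\|\cdot\|_{\tau'}\leqslant\|\cdot\|_\tau$ for $\tau'<\tau$. Let $\mathfrak B$ be a bilinear map satisfying \eqref{CK}. For $\theta_0\in X_\tau$ and $\tau'<\tau$, there is $T'>0$ such that the problem $\partial_t\theta=\mathfrak B(\theta,\theta)$, $\theta(0)=\theta_0$, has a solution in $C^1([0,T'];X_{\tau'})$. Two solutions with the same datum, each continuous with values in some $X_\tau$, coincide.
\end{theorem}

The last lemma shows that admissible solutions exist beyond the singular time.

\begin{lemma}\label{lem:exist}
Every $\theta_0\in L^\infty(\bD)$ has a global admissible solution.
\end{lemma}

\begin{proof}
Replace the velocity by
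\[
u_n\triangleq\frac1{\Gamma(1-\frac\alpha2)}\int_{1/n}^\infty s^{-\frac\alpha2}\nabla^\perp e^{s\Delta}\theta_n\,\dd s.
\]
This field is divergence-free and tangent to the boundary, and its $C^1$ norm is bounded by $C_n\|\theta_n\|_{L^1}$. The usual fixed point argument on the flow gives a global solution $\theta_n$, which is the composition of $\theta_0$ with an area-preserving diffeomorphism. Thus $\beta(\theta_n)$ is transported by $u_n$ for every $\beta$.

By \eqref{heat}, the fields $u_n$ are bounded in $C^{1-\alpha}(\overline\bD)$. So the functions $\beta(\theta_n)$ are weak-$*$ equicontinuous in time. We extract a subsequence diagonally over a countable set of $\beta$ that is dense for local uniform convergence. Along it, $\beta(\theta_n(t))\rightharpoonup\theta_\beta(t)$ for all $\beta$ and all $t$. The fields $u_n$ converge, uniformly on compact time intervals, to the velocity of $\theta\triangleq\theta_{\rm id}$. All the defining properties of admissibility pass to the limit.
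\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides. \emph{Arch. Rational Mech. Anal.} 127 (1994).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, Nonlocal minimal surfaces. \emph{Comm. Pure Appl. Math.} 63 (2010).

\bibitem{CMT} P. Constantin, A. Majda and E. Tabak, Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar. \emph{Nonlinearity} 7 (1994).

\bibitem{CN1} P. Constantin and H. Q. Nguyen, Global weak solutions for SQG in bounded domains. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{CN2} P. Constantin and H. Q. Nguyen, Local and global strong solutions for SQG in bounded domains. \emph{Phys. D} 376/377 (2018).

\bibitem{CFMR} D. C\'ordoba, M. A. Fontelos, A. M. Mancho and J. L. Rodrigo, Evidence of singularities for a family of contour dynamics equations. \emph{Proc. Natl. Acad. Sci. USA} 102 (2005).

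\bibitem{EMV} M. Escobedo, S. Mischler and J. J. L. Vel\'azquez, On the fundamental solution of a linearized Uehling--Uhlenbeck equation. \emph{Arch. Ration. Mech. Anal.} 186 (2007).

\bibitem{GP} F. Gancedo and N. Patel, On the local existence and blow-up for generalized SQG patches. \emph{Ann. PDE} 7 (2021).

\bibitem{HXX} T. Hmidi, L. Xue and Z. Xue, Emergence of time periodic solutions for the generalized surface quasi-geostrophic equation in the disc. \emph{J. Funct. Anal.} 285 (2023).

\bibitem{ISG} D. Iftimie, T. C. Sideris and P. Gamblin, On the evolution of compactly supported planar vorticity. \emph{Comm. Partial Differential Equations} 24 (1999).

\bibitem{JZ} J. Jeon and A. Zlato\v{s}, Well-posedness and finite time singularity for touching g-SQG patches on the plane. arXiv:2509.01687.

\bibitem{JKM} I.-J. Jeong, J. Kim and H. Miura, Wellposedness of inviscid SQG in the half-plane. arXiv:2506.06601.

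\bibitem{JKY} I.-J. Jeong, J. Kim and Y. Yao, On well-posedness of $\alpha$-SQG equations in the half-plane. \emph{Trans. Amer. Math. Soc.} 378 (2025).

\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v{s}, Finite time singularity for the modified SQG patch equation. \emph{Ann. of Math.} 184 (2016).

\bibitem{KS} A. Kiselev and V. \v{S}ver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation. \emph{Ann. of Math.} 180 (2014).

\bibitem{LSU} O. A. Lady\v{z}enskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}. Amer. Math. Soc., 1968.

\bibitem{MTXX} Q. Miao, C. Tan, L. Xue and Z. Xue, Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane. arXiv:2410.19273.

\bibitem{N} H. Q. Nguyen, Global weak solutions for generalized SQG in bounded domains. \emph{Anal. PDE} 11 (2018).

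\bibitem{Ni} T. Nishida, A note on a theorem of Nirenberg. \emph{J. Differential Geom.} 12 (1977).

\bibitem{Xu} X. Xu, Fast growth of the vorticity gradient in symmetric smooth domains for 2D incompressible ideal flow. \emph{J. Math. Anal. Appl.} 439 (2016).

\bibitem{Z} A. Zlato\v{s}, Local regularity and finite time singularity for the generalized SQG equation on the half-plane. \emph{Duke Math. J.} 174 (2025); arXiv:2305.02427.

\end{thebibliography}

\end{document}
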